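\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}{Example}

\newcommand{\D}{\mathbb{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\mean}[1]{\big\langle #1 \big\rangle}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\med}{med}

\begin{document}

\title[Asymptotic formulas for growth and oscillation]{Asymptotic formulas for growth and oscillation of solutions of complex LDE's}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $P(z)$ be the perimeter of the convex hull of the characteristic roots of
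\begin{equation*}
f^{(k)}+A_{k-2}f^{(k-2)}+\dotsb+A_0f=0,\quad k\geq 2.
\end{equation*}
For arbitrary entire coefficients, not all zero, almost every solution is shown to have
$(1+o(1))(2\pi)^{-2}\int_{|z|=r}P(z)\,|dz|$ zeros in $|z|\leq r$, when $r$ avoids a set of finite logarithmic measure. A companion formula gives its Nevanlinna characteristic. In the unit disc the formulas hold on a set of radii of upper density one, provided that some coefficient is not bounded by any power of $1/(1-|z|)$, and this threshold is sharp. It is also proved that Cartan's second main theorem, with a slowly growing number of targets, is an asymptotic equality for every transcendental linearly non-degenerate curve. This extends a theorem of Yamanoi to all dimensions. A conjectured bound for the proximity to points in the projective plane is shown to hold for curves without inflection points, and to fail in general.
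\end{abstract}

\maketitle

\section{Introduction}

Three quantities are attached to the differential equation
\begin{equation}\label{de}
f^{(k)}+A_{k-2}f^{(k-2)}+\dotsb+A_1f'+A_0f=0,\quad k\geq2,
\end{equation}
namely the size of the coefficients, the growth of the solutions and the number of their zeros. Here the coefficients are analytic in $D(0,R)$, which is either the unit disc $\D$ or the plane $\C$, and they do not all vanish identically. Much of complex oscillation theory is devoted to comparing these quantities; see \cite{HKR,HR,Pom}. Chyzhykov, Gr\"ohn, Heittokangas and R\"atty\"a \cite{CGHR} proved that they determine one another in a wide family of growth scales. These scales do not detect constant factors, and so they leave open how many zeros a solution has.

Asymptotic formulas are known for special coefficients. For constant coefficients, P\'olya \cite{Pol} expressed the number of zeros by the perimeter of a convex polygon. Polynomial coefficients can be treated by asymptotic integration \cite{Nev,Pet}. Recently Li \cite{Li} found the number and the limiting distribution of the zeros of generic solutions when the coefficients are exponential sums, or perturbations of these by functions of smaller exponential type. The constants there are again given by perimeters.

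The purpose of this paper is to show that one formula covers all entire coefficients. In the case of $f''+Af=0$ it states that
\begin{equation}\label{intro1}
n(r,1/f)\sim\frac1{\pi^2}\int_{|z|=r}|A(z)|^{1/2}\,|dz|
\end{equation}
for almost every solution. In addition, \emph{every} non-trivial solution satisfies
\begin{equation}\label{intro2}
2\,T(r,f)-N(r,1/f)\sim\frac1{\pi^2}\int_{D(0,r)}|A(z)|^{1/2}\,\frac{dm(z)}{|z|},
\end{equation}
where $m$ is the area measure. Nothing is assumed about the order, the regularity or the zeros of $A$. A small set of radii has to be excluded.

The proof runs as follows. A variance identity shows that, for most radii and in the mean, all coefficients behave locally like powers of $z$ with one common rate. After an exponential change of variable, \eqref{de} is then close to an equation with constant coefficients on each short radial segment. The growth along the segment is a support function of the set of characteristic roots. Averaging over the circle turns the support function into the perimeter.

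The second aim is to account for the solutions which are unusually small on a part of the circle. Cartan's second main theorem bounds their total contribution from above. Yamanoi \cite{Yam} proved that, for meromorphic functions, the bound is attained if the targets may depend on $r$. Eremenko \cite{Ere} raised the problem of equality for holomorphic curves, and solved it when the coordinates satisfy linear differential equations with polynomial coefficients. We obtain an equality of Yamanoi's type for all transcendental linearly non-degenerate curves. The main tool for this is the area estimate for logarithmic derivatives in \cite{CGHR}.

Sections~\ref{sec:de} and~\ref{sec:curves} contain the statements and the examples. Logarithmic derivatives are treated in Section~\ref{sec:log}, and the theorems are proved in Sections~\ref{sec:main}--\ref{sec:cartan}.

\section{Results on differential equations}\label{sec:de}

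We use the standard notation of Nevanlinna theory, and write $\langle u\rangle_r$ for the mean value of $u$ on $|z|=r$. Let $F=(f_1,\dotsc,f_k)$ be a fundamental system of \eqref{de}, normalized by $\|F(0)\|=1$, and put
\begin{equation}\label{Td}
F_d=F\wedge F'\wedge\dotsb\wedge F^{(d-1)},\quad T_d(r)=\mean{\log\|F_d\|}_r,\quad d=1,\dotsc,k.
\end{equation}
Thus $T=T_1$ is the Cartan characteristic of $F$.

Let $\lambda_1(z),\dotsc,\lambda_k(z)$ be the roots of $\lambda^k+A_{k-2}(z)\lambda^{k-2}+\dotsb+A_0(z)$, and write $\lambda_I=\sum_{i\in I}\lambda_i$. Let $P_d(z)$ be the perimeter of the convex hull of the points $\lambda_I(z)$ with $\#I=d$. The perimeter of a segment is twice its length. Define
\begin{equation*}
\PP_d(r)=\frac1{4\pi^2}\int_{D(0,r)}P_d(z)\,\frac{dm(z)}{|z|},\qquad Q=\sum_{j=0}^{k-2}|A_j|^{\frac1{k-j}},
\end{equation*}
and abbreviate $P=P_1$ and $\PP=\PP_1$. The roots sum to zero, and hence $P_d\asymp Q$ for $1\leq d\leq k-1$.

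The logarithmic measure of a set $E$ of radii is $\int_Edr/r$. The lower density of $E\subset[0,1)$ is $\liminf_{r\to1^-}|E\cap[r,1)|/(1-r)$.

\begin{theorem}\label{thm:weyl}
Suppose that $R=\infty$, or that $R=1$ and $(1-|z|)^pQ(z)$ is unbounded in $\D$ for every $p>0$. Then there is a set $E\subset[1/2,R)$, of finite logarithmic measure if $R=\infty$ and of lower density zero if $R=1$, such that the following assertions hold as $r\to R^-$ outside $E$:
\begin{enumerate}
\item[\rm(i)] $T_d(r)\sim\PP_d(r)$ for $d=1,\dotsc,k-1$;
\item[\rm(ii)] $T(r,f)\leq(1+o(1))\,\PP(r)$ for every solution $f$ of \eqref{de};
\item[\rm(iii)] every solution $f$ whose initial values lie outside a certain pluripolar subset of $\C^k$ satisfies
\begin{equation*}
T(r,f)\sim N(r,1/f)\sim\PP(r),\qquad n(r,1/f)\sim\frac1{4\pi^2}\int_{|z|=r}P(z)\,|dz|.
\end{equation*}
\end{enumerate}
\end{theorem}

The set $E$ is described by the functions
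\begin{equation*}
S(r)=\int_0^r\langle Q\rangle_t\,dt,\qquad\nu(r)=\frac{rS'(r)}{S(r)},\qquad\kappa(r)=\frac{r\nu'(r)}{\nu(r)^2}.
\end{equation*}
Here $S\asymp\PP$, and $\nu$ plays the role of a central index. Some comments on Theorem~\ref{thm:weyl} are in order.

(a) For $f^{(k)}+Af=0$ we have $P=2k\sin(\pi/k)|A|^{1/k}$. Pluripolar sets have measure zero, so \eqref{intro1} follows.

(b) The usual removal of a term $A_{k-1}f^{(k-1)}$ does not move the zeros of solutions. The formulas for $n$ and $N$ therefore apply to such equations after this reduction.

(c) If $\kappa(r)\to0$ and eventually $\nu(r)\leq S(r)$, then no exceptional set is needed. If $R=1$ and $(1-r)\nu(r)\to\infty$, then $E$ can be taken to have density zero.

(d) Let $R=\infty$, and let $g_1,\dotsc,g_q$ be solutions, any $k$ of which are linearly independent. By (i) and Cartan's second main theorem,
$\sum_jN(r,1/g_j)\geq(q-k-o(1))\PP(r)$ outside a set of finite logarithmic measure.

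\medskip

Solutions may be zero-free, so (iii) cannot hold for all of them. The next result has no exceptional solutions.

\begin{theorem}\label{thm:every}
Under the hypotheses of Theorem~\ref{thm:weyl}, every non-trivial solution $f$ of \eqref{de} satisfies
\begin{equation}\label{every}
\bigg\langle\min_{1\leq j\leq k}\bigg|\log|f(z)|-\frac{\Real(z\lambda_j(z))}{\nu(r)}\bigg|\bigg\rangle_r=o\big(\PP(r)\big)
\end{equation}
as $r\to R^-$ outside a set, depending on $f$, which has logarithmic density zero if $R=\infty$ and lower density zero if $R=1$. If $k=2$, then \eqref{intro2} holds outside such a set.
\end{theorem}

For $k=2$ the ratio $T(r,f)/\PP(r)$ thus lies asymptotically between $1/2$ and $1$, and its value is determined by the zeros of $f$. Both theorems rest on the following estimate, which makes no reference to the behavior of the coefficients near $|z|=R$. Write
\begin{equation*}
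H_d(z)=\max_{\#I=d}\Real\big(z\lambda_I(z)\big).
\end{equation*}

\begin{theorem}\label{thm:main}
There are constants $c=c(k)>0$ and $C=C(F)>0$ with the following property. Suppose that $\nu(r)\leq S(r)$ and
\begin{equation*}
\delta=\big(\kappa(r)+1/S(r)\big)^c\leq1/10.
\end{equation*}
If $t=re^{s/\nu(r)}$, where $\log\delta\leq s\leq-\delta$, and $1\leq d\leq k-1$, then
\begin{gather}
\mean{\,\big|\log\|F_d\|-H_d/\nu(r)\big|\,}_t\leq C\delta S(r),\label{main1}\\
|T_d(t)-e^s\PP_d(r)|+|\PP_d(t)-e^s\PP_d(r)|\leq C\delta S(r).\label{main2}
\end{gather}
\end{theorem}

The following examples show that neither the growth hypothesis in $\D$ nor the exceptional set in $\C$ can be dropped from Theorem~\ref{thm:weyl}.

\begin{example}\label{ex:disc}
Let $g$ be analytic with $g'$ zero-free. The functions $(g')^{-1/2}e^{\pm g}$ solve $f''+Af=0$, where $A=-(g')^2+\{g,z\}/2$ and $\{g,z\}$ is the Schwarzian derivative. Moreover, $T(r)=\langle|\Real g|\rangle_r+O(1)$.

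Take $g(z)=e^{i\alpha}(1-z)^{-p}$ in $\D$, where $p\geq2$, and let $J_p=\int_\R(1+y^2)^{-p/2}\,dy$. Since $|A|^{1/2}=|g'|+O(|1-z|^{-1})$, we have
\begin{equation*}
\PP(r)\sim\frac{pJ_{p+1}(1-r)^{1-p}}{\pi^2(p-1)},\qquad
T(r)\sim\frac{(1-r)^{1-p}}{2\pi}\int_\R\bigg|\Real\frac{e^{i\alpha}}{(1-iy)^p}\bigg|\,dy.
\end{equation*}
The mean over $\alpha$ of $\lim T(r)/\PP(r)$ is $(p-1)J_p/(pJ_{p+1})=J_{p+2}/J_{p+1}<1$. Hence, for each $p$, the limit is less than one for some $\alpha$. If $p=2$, it equals $\pi/4$ for every $\alpha$.
\end{example}

\begin{example}
Keep the notation of Example~\ref{ex:disc}. Suppose that $\log g_n'$ is a polynomial, $g_n(0)=0$, and $T(r_j)<0.8\,\PP(r_j)$ for $j\leq n$. Put $\varrho=r_n+2$, and multiply $g_n'$ by $(1+\varepsilon/(\varrho-z))^3$, which is zero-free in $D(0,\varrho)$. The $n$ inequalities persist if $\varepsilon>0$ is small. The new primitive is asymptotic to a multiple of $(\varrho-z)^{-2}$ at $\varrho$, and so $T(r)/\PP(r)\to\pi/4<0.8$ as $r\to\varrho^-$. Choose $r_{n+1}\in(\varrho-1,\varrho)$ accordingly, and let $\log g_{n+1}'$ be a long Taylor polynomial of the logarithm of the product. If the successive changes are small enough on $|z|\leq r_n+1$, the process converges to an entire coefficient with $T(r_n)\leq0.8\,\PP(r_n)$ for all $n$.
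\end{example}

\section{Results on holomorphic curves}\label{sec:curves}

In this section $F=(f_1,\dotsc,f_k)$ consists of any linearly independent analytic functions in $D(0,R)$ without common zeros, and $\|F(0)\|=1$. Their Wronskian $W$ may have zeros, so the coefficients of the corresponding differential equation may have poles. We keep the notation \eqref{Td}. For $1\leq d\leq k-1$ and an integer $q\geq2$, let
\begin{equation*}
m_{d,q}(r)=\sup_{V_1,\dotsc,V_q}\bigg\langle\max_{1\leq l\leq q}\log\frac{\|F\|}{\dist(F,V_l)}\bigg\rangle_r,
\end{equation*}
where the $V_l$ are $d$-dimensional linear subspaces of $\C^k$ and the distance is Euclidean. For $k=2$ this is the modified proximity function of \cite{Yam}. Proximity functions of all dimensions, with fixed targets, are used in \cite{Ere}. It is shown there that hyperplanes in general position do not suffice for equality in Cartan's theorem.

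\begin{theorem}\label{thm:cartan}
Let $0<r_0\leq r<\varrho<R$ and $\varrho\leq2r$. Put $X=\varrho/(\varrho-r)$ and $K=2+\log X+T(\varrho)$. Then
\begin{equation*}
\big|m_{d,q}(r)-T(r)-T_d(r)+T_{d+1}(r)\big|\lesssim XK\,\frac{\log q}q+\log(qXK)+\log^+r,
\end{equation*}
where the comparison constant depends only on $F$ and $r_0$.
\end{theorem}

The main terms telescope when they are summed over $d$.

\begin{corollary}\label{cor:cartan}
Let $R=\infty$ and $T(r)/\log r\to\infty$. Suppose that $\log q(r)=o(T(r))$, and that $q(r)\geq(\log(T(r)/\log r))^{1+\varepsilon}$ for some $\varepsilon>0$ and all large $r$. Then
\begin{equation*}
\sum_{d=1}^{k-1}m_{d,q(r)}(r)+N(r,1/W)=k\,T(r)+o\big(T(r)\big)
\end{equation*}
outside a set of finite logarithmic measure. If $q(r)=\lceil T(r)^2\rceil$, then the error is $O(\log T(r)+\log r)$.
\end{corollary}

Yamanoi's theorem is the case $k=2$, with the exponent $20$ in place of $1+\varepsilon$ and an exceptional set of logarithmic density zero. For equation \eqref{de}, each term can be read from the coefficients.

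\begin{corollary}\label{cor:defect}
Let $F$ be a fundamental system of \eqref{de} in $\C$, and let $q(r)$ be as in Corollary~\ref{cor:cartan}. Then
\begin{equation*}
m_{d,q(r)}(r)=\PP(r)+\PP_d(r)-\PP_{d+1}(r)+o\big(\PP(r)\big)
\end{equation*}
outside a set of finite logarithmic measure. In particular, if $k=3$, then $m_{1,q(r)}(r)\sim T(r)$ and $m_{2,q(r)}(r)\sim2T(r)$ outside such a set.
\end{corollary}

A conjecture recorded in \cite[Section~3]{Ere} asserts that, for $k=3$,
\begin{equation}\label{conj}
\liminf_{r\to\infty}\frac1{T(r)}\bigg\langle\max_l\log\frac{\|F\|}{\dist(F,V_l)}\bigg\rangle_r\leq1
\end{equation}
for any finitely many points $V_l$ of the projective plane. If $W$ is zero-free, then $W^{-1/3}F$ solves an equation of the form \eqref{de}. Corollary~\ref{cor:defect} thus proves \eqref{conj} for all transcendental curves without inflection points. Without this restriction the conjecture is false, even for curves of finite order.

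\begin{example}
Let $\zeta=x+iy$ and $\chi=-2\Real\cos2\pi\zeta$. The function which equals $0$, $\max\{0,\chi\}$, $\max\{-1,\chi\}$ and $-1$ for $x\leq0$, $0\leq x\leq\frac12$, $\frac12\leq x\leq1$ and $x\geq1$, respectively, is subharmonic. Let $\varphi$ be its restriction to $(0,11)\times(0,2)$, extended by zero. Then $\varphi$ is bounded, $\varphi\geq-1$, and $\varphi$ is subharmonic off the tree
\begin{equation*}
\Gamma=\big([0,11]\times\{0,2\}\big)\cup\big(\{11\}\times[-1,2]\big).
\end{equation*}
Let $\Omega$ be the $\varepsilon$-neighborhood of $\Gamma$, where $\varepsilon<1/4$, and let $B=D(11-i,\varepsilon/2)$. Let $g$ be the Green potential in $\Omega$ with $\Delta g=-1_B$, extended by zero. For large $a$, the function $u_1=\max\{\varphi,ag-1\}$ equals $ag-1$ near $\Gamma$ and $\varphi$ off $\Omega$. Hence it is continuous, and $\Delta u_1\geq-a1_B$. Put $u_2(\zeta)=u_1(10+3i-\zeta)$.

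Let $\psi_1$ and $\psi_2$ equal $e^{4x}|\cos\pi y|$ in $|y+1|<\frac12$ and in $|y-4|<\frac12$, respectively, and zero elsewhere. Since $\Delta\psi_j\geq(16-\pi^2)\psi_j$, the functions
\begin{equation*}
w_j(\zeta)=a'\psi_j(\zeta)+\sum_{n\in\Z}e^{52n}u_j(\zeta-13n),\quad j=1,2,
\end{equation*}
are subharmonic for large $a'$. They are $O(e^{4x})$, and they vanish unless $-\frac32<y<\frac92$. Both equal $-e^{52n}$ on the translate of $(1,9)\times(1+\varepsilon,2-\varepsilon)$ by $13n$. They are simultaneously positive only in the corresponding translates of $(0,1)\times(1-\varepsilon,1+\varepsilon)$ and $(9,10)\times(2-\varepsilon,2+\varepsilon)$, where the smaller one is at most $e^{52n}\sup\varphi$.

Let $v_j$ be the sum of all translates of $w_j(\zeta)+w_j(\zeta-\frac{13}2-7i)$ by multiples of $14i$. Every vertical line crosses a rectangle on which $v_1$ and $v_2$ are both negative. If $\med$ denotes the median and $\varepsilon$ is small, it follows that
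\begin{equation}\label{median}
\int_0^{14}\med\{0,v_1,v_2\}\,dy\leq-c_0e^{4x},\quad x\in\R,
\end{equation}
for some $c_0>0$. In the variable $z=e^{\pi\zeta/7}$, the $v_j$ are subharmonic in $\C$ and are $O(|z|^\rho)$, where $\rho=28/\pi$.

For every subharmonic function $v$ of finite order there is an entire function $f$ with $\langle|\log|f|-v|\rangle_r=O(\log r)$; see \cite{GG}. Choose such $f_1,f_2$ for $v_1,v_2$. Let $F$ be the normalized multiple of $(1,f_1,f_2)$, and let $V_1,V_2,V_3$ be the coordinate axes. Up to $O(\log r)$, the mean in \eqref{conj} equals $T(r)-\langle\med\{0,v_1,v_2\}\rangle_r$. As $T(r)\lesssim r^\rho$, \eqref{median} contradicts \eqref{conj}. Finally, the curve comes arbitrarily close to each of the three coordinate points, so it lies in no line.
\end{example}

\section{Estimates for logarithmic derivatives}\label{sec:log}

The first lemma replaces the Wiman--Valiron theory. The idea of reading a second logarithmic derivative as a variance goes back to Rosenbloom \cite{Ros}, who applied it to power series. Coefficients which vanish identically are omitted from the sums.

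\begin{lemma}\label{lem:var}
Let $\beta_j=1+zA_j'/((k-j)A_j)$. Then
\begin{equation}\label{var}
\sum_j\frac1{2\pi}\int_{D(0,r)}|A_j|^{\frac1{k-j}}\bigg|\frac{\beta_j}{\nu(r)}-1\bigg|^2\frac{dm(z)}{|z|}=\kappa(r)S(r).
\end{equation}
Moreover, $\nu$ is continuously differentiable and non-decreasing, $\nu\geq1$, and
\begin{equation}\label{tails}
\int_r^R\kappa(t)\,\frac{dt}t\leq\frac1{\nu(r)},\qquad\int_r^R\frac{\nu(t)}{S(t)}\,\frac{dt}t\leq\frac1{S(r)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\mu_j$ be the measure $|A_j|^{1/(k-j)}\,dm/(2\pi|z|)$ on $D(0,r)$, and let $\vartheta=r\,d/dr$. The total mass of these measures is $S(r)$. Integrating the radial derivative of $|z||A_j|^{1/(k-j)}$ gives $\vartheta S=\sum_j\int\Real\beta_j\,d\mu_j$. The Hardy--Stein identity \cite{Ste}
\begin{equation*}
\vartheta\mean{|g|^p}_r=\frac{p^2}{2\pi}\int_{D(0,r)}|g|^{p-2}|g'|^2\,dm,\quad p>0,
\end{equation*}
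applied to $g=z^{k-j}A_j$ and $p=1/(k-j)$, gives $\vartheta^2S=\sum_j\int|\beta_j|^2\,d\mu_j$. Therefore
\begin{equation*}
\sum_j\int|\beta_j-\nu|^2\,d\mu_j=\vartheta^2S-\nu^2S=S\,\vartheta\nu,
\end{equation*}
which is \eqref{var}. In particular, $\kappa\geq0$. Since $Q$ is subharmonic, $S$ is convex, and so $\nu\geq1$. Finally, $\kappa=-\vartheta(1/\nu)$ and $\nu/S=-\vartheta(1/S)$.
\end{proof}

The second lemma is the classical lemma on the logarithmic derivative, in a form which is uniform over linear combinations. Let $F=(f_1,\dotsc,f_k)$ consist of linearly independent meromorphic functions in $D(0,R)$. Let $M$ be the matrix with rows $F,F',\dotsc,F^{(k-1)}$, and let $W_I$ be the Wronskian of $\{f_l:l\in I\}$. Let $\mathcal H$ consist of all the $W_I$ and of at most $kq$ functions $a_1f_1+\dotsb+a_kf_k$ with $\|a\|=1$. Put
\begin{equation*}
\Lambda=2+\max\big\{|h^{(j)}/h|:h\in\mathcal H,\ 1\leq j\leq k\big\}.
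\end{equation*}

\begin{lemma}\label{lem:log}
Let $0<r_0\leq r<\varrho<R$, $\varrho'=(r+\varrho)/2$ and $X=\varrho/(\varrho-r)$. Suppose that $K\geq2+\log X$ and $T(\varrho,f_l)\leq K$ for all $l$. Then
\begin{equation*}
T(\varrho',W_I)\lesssim K,\qquad\langle\log\Lambda\rangle_r\lesssim\log(qXK),
\end{equation*}
with constants depending only on $F$ and $r_0$. Moreover, for some $C=C(k)$,
\begin{equation}\label{minors}
\|F_d\|\leq\|\wedge^dM\|\leq\Lambda^C\|F_d\|,\quad d=1,\dotsc,k.
\end{equation}
\end{lemma}

\begin{proof}
For a meromorphic function $h\not\equiv0$, let
\begin{equation*}
K_h=1+\big|\langle\log|h|\rangle_{r_0}\big|+\max_{r_0\leq t\leq\varrho}\bigg(m(t,h)+\int_{r_0}^tn(x,h)\,\frac{dx}x\bigg).
\end{equation*}
By Jensen's formula, $\langle|\log|h||\rangle_{\varrho'}\lesssim K_h$, and $h$ has $O(XK_h)$ zeros and poles $z_n$ in $|z|\leq\varrho'$. Differentiating the Poisson--Jensen formula for this disc, we obtain
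\begin{equation*}
\bigg|\frac{h^{(j)}(z)}{h(z)}\bigg|^{1/j}\lesssim\max_{1\leq i\leq j}\big|(\log h)^{(i)}(z)\big|^{1/i}\lesssim X^2K_h+\sum_n\frac1{|z-z_n|},\quad|z|=r.
\end{equation*}
Consequently,
\begin{equation}\label{half}
\mean{|h^{(j)}/h|^{1/(2j)}}_r\lesssim XK_h.
\end{equation}
If $h=\sum a_lf_l$ and $\|a\|=1$, then $\langle\log|h|\rangle_{r_0}$ is bounded independently of $a$, by linear independence and compactness. Hence $K_h\lesssim K$. Applying \eqref{half} on $|z|=\varrho'$ gives $T(\varrho',f_l^{(j)})\lesssim K$, and so $T(\varrho',W_I)\lesssim K$. We may now apply \eqref{half} to $W_I$, with $\varrho'$ in place of $\varrho$. Summation over $h$ and $j$, and the concavity of the logarithm, give the estimate for $\Lambda$.

Write $W_i=W(f_1,\dotsc,f_i)$ and $W_0=1$. The Frobenius factorization states that
\begin{equation}\label{frob}
L_if:=\frac{W(f_1,\dotsc,f_i,f)}{W_i}=\Big(\frac d{dz}-g_i\Big)\dotsm\Big(\frac d{dz}-g_1\Big)f,\quad g_i=\frac{W_i'}{W_i}-\frac{W_{i-1}'}{W_{i-1}}.
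\end{equation}
Apply this to $\{f_l:l\in I\}$, where $\#I=d$. It shows that, for $l\in I$ and $j<k$, the derivative $f_l^{(j)}$ is a combination of $f_l,\dotsc,f_l^{(d-1)}$, with coefficients which are independent of $l$ and bounded by a power of $\Lambda$. Every minor of $M$ with column set $I$ is therefore bounded by $\Lambda^C|W_I|$. Since $F_d=(W_I)_{\#I=d}$ is a row of $\wedge^dM$, this proves \eqref{minors}.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Two auxiliary results are needed. The first is a matrix version of the growth estimates in \cite{HKR,Pom}.

\begin{lemma}\label{lem:crude}
Let $F$ be a fundamental system of \eqref{de}, and let $r_0>0$. Then
\begin{equation*}
\mean{\log^+\|M\|+\log^+\|M^{-1}\|}_t\lesssim S(t)+\log^+S'(t),\quad r_0\leq t<R.
\end{equation*}
\end{lemma}

\begin{proof}
On a fixed ray, let $\mu(t)=1+\max_{x\leq t}Q(xe^{i\theta})$ and $Y=\diag(1,\mu^{-1},\dotsc,\mu^{1-k})M$. The function $\mu$ is non-decreasing and locally absolutely continuous. We have
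\begin{equation*}
\frac{dY}{dt}=\Big(\mu B-\frac{\mu'}\mu D_0\Big)Y,\qquad D_0=\diag(0,1,\dotsc,k-1),
\end{equation*}
where $\|B\|\lesssim1$. The second term does not increase the norms of the columns of $Y$. Hence $\log^+\|M(te^{i\theta})\|\lesssim1+\log\mu(t)+\int_0^t\mu$. By the Hardy--Littlewood maximal theorem \cite[Theorem~1.9]{Dur}, the mean of $\mu(t)$ over $\theta$ is $O(1+S'(t))$. Also $1+t\lesssim S(t)$ for $t\geq r_0$, by convexity. Finally, $\det M$ is constant, and so $\|M^{-1}\|\lesssim\|M\|^{k-1}$.
\end{proof}

The second is a finite-time form of Perron's theorem \cite{Per} on the stability of the exponents of a constant system.

\begin{lemma}\label{lem:perron}
Let $B$ be an $n\times n$ matrix whose eigenvalues have real parts $\mu_1\geq\dotsb\geq\mu_n$. Let $B_1$ be continuous on $[0,\tau_0]$, and suppose that $\|B\|\leq C_0$ and $\|B_1\|\leq C_0\delta^n$, where $0<\delta\leq1/2$. For each non-trivial solution of $\xi'=(B+B_1)\xi$ there is a convex piecewise linear function $\ell$, with $\ell(0)=0$ and with slopes among the $\mu_i$, such that
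\begin{equation*}
\log\frac{\|\xi(\tau)\|}{\|\xi(0)\|}=\ell(\tau)+O\Big(\delta\tau+\log\frac1\delta\Big).
\end{equation*}
The fundamental matrix $\Phi$ which is the identity at $\tau=0$ satisfies $\log\|\Phi(\tau)\|=\mu_1\tau+O(\delta\tau+\log(1/\delta))$. The constants depend only on $n$ and $C_0$.
\end{lemma}

\begin{proof}
Make $B$ upper triangular by a unitary transformation, and conjugate by $\diag(\delta^{-1},\dotsc,\delta^{-n})$. This changes logarithms of norms by $O(\log(1/\delta))$. The system becomes diagonal, apart from a perturbation of norm at most $\eta$, where $\eta\asymp\delta$.

Divide the $\mu_i$ into clusters by cutting at every gap longer than $2n\eta$, and divide the coordinates into the corresponding blocks. The closed $n\eta$-neighborhoods of the clusters are disjoint intervals of length $O(\delta)$. Whenever a block has the largest norm among all blocks, the logarithmic derivative of its norm lies in its own interval.

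Fix a cut, and compare the largest norm of a block above it with the largest norm of a block below it. If the two are equal, then the former has the larger right derivative. Thus, once the former is at least the latter, it remains so. It follows that $[0,\tau_0]$ splits into at most $n$ intervals, on each of which one block is largest, and that these blocks occur in increasing order. On each interval, let the slope of $\ell$ be the largest $\mu_i$ in the relevant cluster. This proves the first assertion. Always $\ell(\tau)\leq\mu_1\tau$, with equality for a solution which starts in the top block. This proves the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $S,\nu,\kappa$ for the values at $r$. Let $p=2^k$ and $c=1/(2k(p+4))$, so that
\begin{equation}\label{delta}
\kappa^{1/(2k)}\leq\delta^{p+4},\qquad S^{-1}\leq\delta^{p+4}.
\end{equation}
Introduce the variable $w=s+iy$, $s\leq0$, by $z=re^{w/\nu}$. Let $\Av$ denote the mean in $y$ over a period $2\pi\nu$. Since $\nu(\cdot)$ is non-decreasing, $S(|z|)\geq e^sS\geq1$ for $s\geq\log\delta$. For such $s$ we thus have $r_0\leq|z|\leq r\lesssim S$, where $r_0$ is defined by $S(r_0)=1$.

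\subsection*{The coefficients}
Put
\begin{equation*}
c_j(w)=\Big(\frac{ze^{-w}}\nu\Big)^{k-j}A_j(z),\qquad u_j=|c_j|^{\frac1{k-j}},\qquad u=\sum_ju_j.
\end{equation*}
A shift by one period multiplies $c_j$ by a unimodular constant. We have
\begin{equation*}
S(re^{s/\nu})=\int_{-\infty}^se^x\Av u(x+iy)\,dx,\qquad\Av u(iy)=S,
\end{equation*}
and $c_j'/c_j=(k-j)(\beta_j/\nu-1)$. By \eqref{var} and H\"older's inequality,
\begin{equation}\label{holder}
\int_{-\infty}^0e^s\Av|\partial_su|\,ds\leq\kappa^{1/2}S,\qquad\int_{-\infty}^0e^s\Av|c_j'|^{\frac1{k-j}}\,ds\lesssim\kappa^{1/(2k)}S.
\end{equation}
The first inequality and \eqref{delta} give
\begin{equation}\label{flat}
|\Av u(s+iy)-S|\leq\delta S,\qquad|S(re^{s/\nu})-e^sS|\leq\delta S,\qquad\log\delta\leq s\leq0.
\end{equation}

Let $w_y=-\delta+iy$, let $R_y$ be the rectangle $[\log\delta,-\delta]\times[y-\pi,y+\pi]$, and put
\begin{equation*}
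\omega(y)=\sum_j\max_{w\in R_y}|c_j(w)-c_j(w_y)|^{\frac1{k-j}}.
\end{equation*}
The diameter of $R_y$ is $O(1/\delta)$. The sub-mean value inequality for $|c_j'|^{1/(k-j)}$, on discs of radius $\delta$, yields
\begin{equation*}
\omega(y)\lesssim\delta^{-4}\sum_j\int_{y-4}^{y+4}\int_{-\infty}^0e^s|c_j'(s+iv)|^{\frac1{k-j}}\,ds\,dv.
\end{equation*}
Hence $\Av\omega\lesssim\delta^pS$, by \eqref{delta} and \eqref{holder}. The periodic function
\begin{equation*}
b=b(y)=u(w_y)+\delta^{-p}\omega(y)+\delta S
\end{equation*}
therefore satisfies $\Av b\lesssim S$. Since $b\geq\delta S\geq\max\{\delta^{-2},S^{1/2}\}$, each of $\log b$, $\log S$ and $\log(1/\delta)$ is $O(\delta b)$.

Fix $y$, and let $B(w)$ be the companion matrix of $\lambda^k+\sum_jc_j(w)b^{j-k}\lambda^j$. Then
\begin{equation}\label{frozen}
\|B(w)\|\lesssim1,\qquad\|B(w)-B(w_y)\|\lesssim\delta^p,\qquad w\in R_y.
\end{equation}
The eigenvalues of $bB(w)$ are $\gamma_i(w)=ze^{-w}\lambda_i(z)/\nu$. The roots of monic polynomials of degree $k$ with bounded coefficients are H\"older continuous of order $1/k$, as unordered $k$-tuples. After renumbering, we thus have
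\begin{equation}\label{roots}
|\gamma_i(w)|\lesssim b,\qquad\gamma_i(w)=\gamma_i(w_y)+O(\delta b),\qquad w\in R_y.
\end{equation}

\subsection*{Integration along a radius}
Let $g=b\nu e^w/z$ and $Y=\diag(1,g^{-1},\dotsc,g^{1-k})M(z)$. Since $dz/dw=z/\nu$ and $A_jg^{j-k}=c_jb^{j-k}$, equation \eqref{de} becomes
\begin{equation*}
\frac{dY}{dw}=\Big(be^wB(w)-\Big(1-\frac1\nu\Big)D_0\Big)Y.
\end{equation*}
On the segment $w=s+iy$, $\log\delta\leq s\leq-\delta$, use the variable $\tau=b(e^s-\delta)$. There $be^s\geq\delta^2S\geq\delta^{-p}$, and so \eqref{frozen} gives
\begin{equation}\label{system}
\frac{dY}{d\tau}=\big(e^{iy}B(w_y)+O(\delta^p)\big)Y.
\end{equation}
The induced system for $\wedge^dY$ has dimension at most $p$. The eigenvalues of its constant part are $e^{iy}\gamma_I(w_y)/b$, where $\gamma_I=\sum_{i\in I}\gamma_i$ and $\#I=d$.

Let $z_y$ be the point corresponding to $w=\log\delta+iy$, and put
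\begin{equation*}
\mathcal E(y)=\delta b+\log^+\|M(z_y)\|+\log^+\|M(z_y)^{-1}\|.
\end{equation*}
By \eqref{flat}, $S(|z_y|)\leq2\delta S$, while $S'(|z_y|)\leq S'(r)\lesssim S^2$. Lemma~\ref{lem:crude} gives $\Av\mathcal E\lesssim\delta S$. Define
\begin{equation*}
h(w,\alpha)=\max_{\#I=d}\Real\big(e^{i\alpha}\gamma_I(w)\big),
\end{equation*}
so that $H_d(z)/\nu=e^sh(s+iy,y)$. On the segment, $|\log|g||\lesssim\delta b$. Hence Lemma~\ref{lem:perron} and \eqref{roots} imply
\begin{equation*}
\log\|\wedge^dM(z)\|=(e^s-\delta)\,h(w_y,y)+O(\mathcal E(y))=H_d(z)/\nu+O(\mathcal E(y)).
\end{equation*}
Apply Lemma~\ref{lem:log} to the radii $t<r$, with $q=2$. Here $X\lesssim\nu/\delta\leq S^2$, and $K\asymp S$ is admissible by Lemma~\ref{lem:crude}. Thus
\begin{equation}\label{Lambda}
\langle\log\Lambda\rangle_t\lesssim\log S\lesssim\delta S,
\end{equation}
and \eqref{main1} follows from \eqref{minors}.

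\subsection*{The mean over the circle}
By Cauchy's formula for the perimeter of a convex set,
\begin{equation*}
\Pi(w):=\frac1{2\pi}\int_{-\pi}^\pi h(w,\alpha)\,d\alpha=\frac{|z|e^{-s}P_d(z)}{2\pi\nu}\lesssim u(w).
\end{equation*}
Let $\Pi_0=\Av\Pi(w_y)$. The function $y\mapsto h(s+iy,y)$ is periodic, so its mean is invariant under translation. By \eqref{roots},
\begin{equation*}
\Av h(s+iy,y)=\Av\frac1{2\pi}\int_{-\pi}^\pi h\big(s+i(y+\alpha),y+\alpha\big)\,d\alpha=\Pi_0+O(\delta S).
\end{equation*}
Together with \eqref{main1}, this gives $T_d(t)=e^s\Pi_0+O(\delta S)$. On the other hand, for $\log\delta\leq s\leq0$,
\begin{equation*}
\PP_d(re^{s/\nu})=\int_{-\infty}^se^x\Av\Pi(x+iy)\,dx=e^s\Pi_0+O(\delta S).
\end{equation*}
Indeed, \eqref{roots} applies for $\log\delta\leq x\leq-\delta$, and the remaining values of $x$ contribute $O(\delta S)$ by \eqref{flat}. The choice $s=0$ shows that $\Pi_0=\PP_d(r)+O(\delta S)$, and \eqref{main2} follows.
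\end{proof}

\section{Proofs of Theorems~\ref{thm:weyl} and \ref{thm:every}}

\begin{proof}[Proof of Theorem~\ref{thm:weyl}]
Call $r$ regular if $\nu(r)\leq S(r)$ and $\kappa(r)\leq\varepsilon(r)$, where the positive function $\varepsilon(r)\to0$ is to be chosen. Let $E_0$ be the set of the other radii in $[1/2,R)$.

If $R=\infty$, then $S(r)\to\infty$. By \eqref{tails}, we can choose $\varepsilon$ so that $\int_1^\infty(\kappa/\varepsilon)\,dr/r<\infty$, and then $E_0$ has finite logarithmic measure.

Let $R=1$. By subharmonicity, $Q(z)\lesssim(1-|z|)^{-2}S((1+|z|)/2)$. Hence $S(r)(1-r)^{2n^2}$ is unbounded for every $n$. Let $r_n>1/2$ be the first point at which this function reaches a sufficiently high level. Its derivative at $r_n$ is non-negative, so we can arrange that
\begin{equation*}
(1-r_n)\nu(r_n)\geq n^2,\qquad(1-r_n)S(r_n)\geq n,\qquad1-r_{n+1}\leq\frac{1-r_n}{n+1}.
\end{equation*}
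Put $\varepsilon=1/n$ on $[r_n,r_{n+1})$. Then \eqref{tails} gives $|E_0\cap[r_n,1)|=o(1-r_n)$. If $(1-r)\nu(r)\to\infty$, we may instead take $\varepsilon=(2^{-n}\nu(1-2^{-n}))^{-1/2}$ on $[1-2^{-n},1-2^{-n-1})$, and then $E_0$ has density zero.

In both cases $r\mapsto r^*=re^{-1/\nu(r)}$ is an increasing homeomorphism of $(0,R)$, and $d\log r^*=(1+\kappa)\,d\log r$. Let $E$ be the part in $[1/2,R)$ of the image of $E_0$. By \eqref{tails}, the logarithmic measure of $E\cap[r,R)$ exceeds that of $E_0\cap[r,R)$ by at most $1/\nu(r)$. Thus $E$ has the asserted size.

Let $r\to R^-$ through regular values, so that $\delta\to0$. Assertion (i) is \eqref{main2} with $s=-1$. Since $H_1\geq0$, \eqref{main1} also gives $\langle\log^+\|F\|\rangle_{r^*}\sim\PP(r^*)$, which implies (ii).

Next, $N(r,1/f)\sim T(r)$ for all solutions outside a pluripolar set. This is known \cite{Sad}, and we recall the argument. Choose $t_n$ with $T(t_n)=n^2$, and let
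\begin{equation*}
v_n(a)=\bigg\langle\log\frac{|a_1f_1+\dotsb+a_kf_k|}{\|F\|}\bigg\rangle_{t_n}.
\end{equation*}
These functions are plurisubharmonic and at most $\log\|a\|$, and they have the same finite mean on the unit sphere. Hence $v=\sum n^{-3/2}v_n$ is plurisubharmonic and not identically $-\infty$. If $v(a)>-\infty$, then $f=\sum a_lf_l$ satisfies $N(t_n,1/f)=n^2+O(n^{3/2})$ by Jensen's formula. The claim follows by monotonicity.

For such $f$, the first part of (iii) is a consequence of (i) and (ii). By \eqref{main2}, the functions
\begin{equation*}
s\mapsto\frac{N(re^{s/\nu(r)},1/f)}{\PP(r)}\quad\text{and}\quad s\mapsto\frac{\PP(re^{s/\nu(r)})}{\PP(r)}
\end{equation*}
tend to $e^s$ on $[-2,-1/2]$. The first is convex. So is the second, because
$P=\int_0^{2\pi}\max_j\Real(e^{i\alpha}\lambda_j)\,d\alpha$ is continuous and subharmonic off a discrete set, and hence subharmonic. Their right derivatives at $s=-1$ therefore tend to $1/e$. This means that $n(r^*,1/f)\sim r^*\PP'(r^*)$, which is the second part of (iii).
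\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:every}]
We may assume that $f=\sum a_lf_l$ with $\|a\|=1$, and that $f\in\mathcal H$. Let $\Delta(r)$ be the left-hand side of \eqref{every} divided by $S(r)$. We claim that there is a constant $C$ such that, for every $L>2$,
\begin{equation}\label{window}
\int_{-L}^{-1}\Delta\big(re^{s/\nu(r)}\big)\,ds\leq C
\end{equation}
for all regular $r$ which are close enough to $R$, depending on $L$.

We use the notation of Section~\ref{sec:main}. Apply the first assertion of Lemma~\ref{lem:perron} to the solution $Ya$ of \eqref{system}, extend $\ell$ linearly, and put $\ell_y(x)=\ell(bx)$. Since $|f|\leq\|Ma\|\leq k\Lambda|f|$, we obtain
\begin{equation*}
\log|f(z)|=\ell_y(e^s)+O\big(\mathcal E(y)+\log\Lambda(z)\big).
\end{equation*}
By \eqref{roots}, $e^s\ell_y'(e^s)$ is within $O(\delta b)$ of one of the numbers $\Real(z\lambda_j(z))/\nu$. The function $\ell_y$ is convex and vanishes at zero, and its slopes are $O(b)$. Hence
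\begin{equation*}
\int_{-L}^{-1}e^{-s}\big|e^s\ell_y'(e^s)-\ell_y(e^s)\big|\,ds=\int_{-L}^{-1}\frac d{ds}\big(e^{-s}\ell_y(e^s)\big)\,ds\lesssim b(y).
\end{equation*}
By \eqref{flat}, $S(|z|)\sim e^sS$ and $\nu(|z|)\sim\nu$ uniformly for $-L\leq s\leq-1$. We now take the mean in $y$, and use $\Av b\lesssim S$, $\Av\mathcal E\lesssim\delta S$ and \eqref{Lambda}. This proves \eqref{window}.

Pass to the variable $x=\log r$. Fix $\eta>0$, let $Z=\{x:\Delta(e^x)>\eta\}$, and let $J$ be a bounded subinterval of $(-\infty,\log R)$ with left endpoint $x_0$. For $-L\leq s\leq-1$, the map $\varphi_s(x)=x+s/\nu(e^x)$ has derivative $1+|s|\kappa$. Its image of $J$ covers $J$, apart from a length at most $L/\nu(e^{x_0})$. By \eqref{tails},
\begin{equation*}
|Z\cap J|\leq\int_J1_Z(\varphi_s(x))\,dx+\frac{2L}{\nu(e^{x_0})}.
\end{equation*}
Average over $s$ and use \eqref{window}. If $e^{x_0}$ is close enough to $R$, then
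\begin{equation*}
|Z\cap J|\leq\frac{C|J|}{\eta(L-1)}+|J\cap\log E_0|+\frac{2L}{\nu(e^{x_0})}.
\end{equation*}
If $R=\infty$, fix $x_0$ and let $|J|\to\infty$. If $R=1$, take $J=[\log r_n,0)$ and let $n\to\infty$. As $L$ is arbitrary, $|Z\cap J|=o(|J|)$ in both cases. Letting $\eta$ tend to zero slowly gives \eqref{every}. The set $E$ may be added to the exceptional set, because in $\D$ both sets are small along the same sequence $\{r_n\}$.

If $k=2$, then $\lambda_2=-\lambda_1$. Hence \eqref{every}, Theorem~\ref{thm:main} and the relation $\nu(r^*)\sim\nu(r)$ for regular $r$ give
\begin{equation*}
\mean{|\log|f||}_r=\frac{\langle H_1\rangle_r}{\nu(r)}+o\big(\PP(r)\big)\sim\PP(r)
\end{equation*}
outside the exceptional set. The left-hand side is $2T(r,f)-N(r,1/f)+O(1)$, and \eqref{intro2} follows.
\end{proof}

\section{Proofs of Theorem~\ref{thm:cartan} and Corollaries~\ref{cor:cartan} and \ref{cor:defect}}\label{sec:cartan}

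As in \cite{Yam}, the circle is cut into short arcs and one target is chosen for each arc. Here the targets come from a singular value decomposition. We need the following consequence of \cite[Theorem~5]{CGHR}. If $h\not\equiv0$ is meromorphic in $D(0,R)$, $0\leq r'<r<\varrho'<R$ and $r\geq r_0$, then
\begin{equation}\label{area}
\int_{r'<|z|<r}\bigg|\frac{h'}h\bigg|\,dm\lesssim\varrho'\bigg(\frac{r-r'}{\varrho'-r'}\log\frac{e(\varrho'-r')}{r-r'}+\log\frac{\varrho'-r'}{\varrho'-r}\bigg)\big(T(\varrho',h)+C\big),
\end{equation}
where $C=C(h,r_0)$.

\begin{proof}[Proof of Theorem~\ref{thm:cartan}]
Dividing $F$ by $f_1$ changes neither $m_{d,q}$ nor $\|F\|\|F_d\|/\|F_{d+1}\|$. After this division the coordinates are meromorphic and $T(\varrho,f_l)\lesssim K$, so Lemma~\ref{lem:log} applies. Let $\sigma_1\geq\dotsb\geq\sigma_k$ denote singular values. Since $\sigma_{d+1}(M)=\|\wedge^{d+1}M\|/\|\wedge^dM\|$, that lemma gives
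\begin{equation*}
U:=\bigg\langle\log\frac{\|F\|}{\sigma_{d+1}(M)}\bigg\rangle_r=T(r)+T_d(r)-T_{d+1}(r)+O\big(\log(XK)\big).
\end{equation*}
It remains to compare $m_{d,q}(r)$ with $U$.

Let $V_1,\dotsc,V_q$ be given. For each $l$ we have $\dist(F,V_l)^2=\sum_i|h_{l,i}|^2$, where the $k-d$ functions $h_{l,i}$ are linear combinations of the coordinates with unit coefficient vectors. Include all of them in $\mathcal H$. Projecting the rows of $M$ onto $V_l$ produces a matrix of rank at most $d$. Hence
\begin{equation*}
\sigma_{d+1}(M)^2\leq\sum_i\sum_{j=0}^{k-1}|h_{l,i}^{(j)}|^2\leq k\Lambda^2\dist(F,V_l)^2.
\end{equation*}
It follows that $m_{d,q}(r)\leq U+O(\log(qXK))$.

For the converse, let $Y$ be the matrix with rows $F,L_1F,\dotsc,L_{k-1}F$, where $L_i$ is given by \eqref{frob}. Then $\|YM^{-1}\|\leq\Lambda^C$, and so
\begin{equation}\label{sigma}
\sigma_{d+1}(Y)\leq\Lambda^C\sigma_{d+1}(M).
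\end{equation}
Since $L_kF=0$, the matrix $Y'Y^{-1}$ has $g_1,\dotsc,g_k$ on the diagonal, ones immediately above it, and zeros elsewhere. Put $G=\max_i|g_i|$. Conjugation by $\diag(1,r,\dotsc,r^{k-1})$ and Gronwall's inequality show that
\begin{equation*}
\log\|Y(z)Y(z_0)^{-1}\|\leq(k-1)|\log r|+\int_\gamma\Big(\frac1r+G\Big)\,|d\zeta|
\end{equation*}
for every path $\gamma$ from $z_0$ to $z$ which avoids the poles of $F$ and the zeros and poles of the $W_i$.

By the singular value decomposition, there is a $d$-dimensional subspace $V(z_0)$ such that the matrix obtained by projecting the rows of $Y(z_0)$ onto $V(z_0)^\perp$ has norm $\sigma_{d+1}(Y(z_0))$. As $F$ is a row of $Y$, we conclude that
\begin{equation}\label{target}
\log\dist\big(F(z),V(z_0)\big)\leq\log\sigma_{d+1}(Y(z_0))+(k-1)|\log r|+\int_\gamma\Big(\frac1r+G\Big)\,|d\zeta|.
\end{equation}

Divide $|z|=r$ into $q$ equal arcs $J$, and put $r'=r(1-1/q)$. Let $\Omega_J$ be the part of the annulus $r'<|z|<r$ lying between $J$ and the origin. For $z,z_0\in J$ and $t\in(r',r)$, let $\gamma$ run radially from $z_0$ to $|\zeta|=t$, then along that circle within $\Omega_J$, and then radially to $z$. Almost all of these paths are admissible, and their lengths are $O(r)$. The mean of $\int_\gamma G\,|d\zeta|$ over $z$, $z_0$ and $t$ is at most a constant times $(q/r)\int_{\Omega_J}G\,dm$.

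Average \eqref{target} over $z\in J$. Choose $z_0$ and $t$ for which the resulting right-hand side does not exceed its mean over $z_0$ and $t$, and put $V_J=V(z_0)$. Adding the contributions of the $q$ arcs, we obtain
\begin{equation*}
\Big\langle\min_J\log\dist(F,V_J)\Big\rangle_r\leq\mean{\log\sigma_{d+1}(Y)}_r+\frac Cr\int_{r'<|z|<r}G\,dm+C(1+\log^+r).
\end{equation*}
Let $\varrho'=(r+\varrho)/2$. Then
\begin{equation*}
\frac1{2q}\leq\frac{r-r'}{\varrho'-r'}\leq\frac{r-r'}{\varrho'-r}\leq\frac{2X}q.
\end{equation*}
By \eqref{area} and Lemma~\ref{lem:log}, the integral of $G$ is $O(rXKq^{-1}\log q)$. In view of \eqref{sigma},
\begin{equation*}
m_{d,q}(r)\geq U-O\Big(XK\,\frac{\log q}q+\log(XK)+\log^+r\Big),
\end{equation*}
and the theorem is proved.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cartan}]
By convexity, $\Theta(r)=(T(r)-T(1))/\log r$ is non-decreasing for $r>1$, and it tends to infinity. Put
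\begin{equation*}
\varrho=r\exp\big((\log\Theta(r))^{-1-\varepsilon/2}\big).
\end{equation*}
Borel's lemma, in the variable $\log r$, shows that $\Theta(\varrho)\leq2\Theta(r)$ outside a set of finite logarithmic measure. For the remaining large $r$, we have $K\lesssim T(r)$ and $X\lesssim(\log\Theta(r))^{1+\varepsilon/2}$. Theorem~\ref{thm:cartan} now gives
\begin{equation}\label{each}
m_{d,q(r)}(r)=T(r)+T_d(r)-T_{d+1}(r)+o\big(T(r)\big).
\end{equation}
If $q(r)=\lceil T(r)^2\rceil$, the error is $O(\log T(r)+\log r)$. Sum over $d$, and note that $T_k(r)=N(r,1/W)+O(1)$ by Jensen's formula.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:defect}]
Since $\PP(r)\gtrsim r$ for large $r$, Theorem~\ref{thm:weyl}(i) and convexity imply $T(r)/\log r\to\infty$. Insert Theorem~\ref{thm:weyl}(i) into \eqref{each}, observing that $T_k$ is constant and $\PP_k=0$. If $k=3$, the sums of two roots are the negatives of the roots, and therefore $\PP_2=\PP$.
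\end{proof}

\end{document}
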